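\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\I}{\mathcal I}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{question*}{Question}
\numberwithin{equation}{section}

\begin{document}
\title{One break forces mode locking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a circle homeomorphism such that $\log Df$ has bounded variation and at least one jump. We show that the set of $t$ for which $f+t$ has irrational rotation number has upper box dimension less than one. Nothing is assumed about the other jumps, which may be infinite in number and may cancel. As an application, almost every piecewise affine circle homeomorphism, with any number of breaks, is Morse--Smale.
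\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
In a monotone family of smooth circle diffeomorphisms, irrational rotation numbers occur for a set of parameters of positive measure, as Arnold~\cite{Arnold} and Herman~\cite{Herman77} showed. Singularities are expected to reverse this, so that almost every parameter is \emph{mode locked}, that is, has a periodic orbit. The mildest classical singularity is a jump of the derivative. It is also a delicate one, because several jumps can cancel along an orbit and leave a map that behaves like a rotation.

We prove in Theorem~\ref{thm:main} that a single jump always forces mode locking outside a set of dimension less than one, whatever the other jumps are. This settles, for circle homeomorphisms, the problem of whether a typical affine interval exchange is Morse--Smale.

\subsection{Maps with breaks}
Write $\T=\R/\Z$. We work with lifts $f:\R\to\R$, $f(x+1)=f(x)+1$. Such a map is of \emph{class $P$} if it is a primitive of $e^{\psi}$, where $\psi$ is periodic, right continuous and of bounded variation on $\T$. A \emph{break} is a jump of $\psi$, that is, an atom of the signed measure $d\psi$.

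\subsubsection{Monotone families}
A family $(f_t)_{t\in\R}$ of class $P$ maps, with $Df_t=e^{\psi_t}$, is \emph{monotone} if there are $K\ge1$ and a finite measure $\nu$ on $\T$ such that
\begin{equation}\label{eq:family}
K^{-1}\le\frac{f_s(x)-f_t(x)}{s-t}\le K\qquad\text{and}\qquad |d\psi_t|\le\nu
\end{equation}
for all $x$ and all $s\ne t$. The family \emph{has a break} if there are $c\in\T$ and $\sigma>0$ with $|d\psi_t(\{c\})|\ge\sigma$ for all $t$. The basic example is $f_t=f+t$, where $f$ is any class $P$ map with a break.

\subsection{Mode locking}
The rotation number $\rho(t)$ of $f_t$ is continuous and nondecreasing in $t$. The compact interval $T_{p/q}=\rho^{-1}(p/q)$ is the \emph{tongue} of $p/q$. The tongues are known to have full measure for maps with a flat piece (Boyd~\cite{Boyd}) and for critical maps (\'Swi\c{a}tek~\cite{Swiatek}). In the critical case the complement has Hausdorff dimension less than one (Graczyk--\'Swi\c{a}tek~\cite{GS}). The first result for breaks is:

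\begin{theorem*}\cite{KV}
If $f$ has exactly one break and is $C^{2+\epsilon}$ elsewhere, then $f+t$ has rational rotation number for almost every $t$.
\end{theorem*}

Khmelev~\cite{Khmelev} obtained results of this type for piecewise smooth maps with several breaks.

\subsubsection{Piecewise affine maps}
For a piecewise affine map the jumps of $\psi$ sum to zero, and there is no nonlinearity to fall back on. These maps arise as return maps on dilation tori. Liousse~\cite{Liousse95} proved that Morse--Smale dynamics is topologically generic for transversely affine foliations, and it is conjectured to be generic in measure as well; see~\cite{GhInv}. Using the Teichm\"uller flow on a moduli space of dilation tori, Ghazouani proved the first case.

\begin{theorem*}\cite{Gh}
Almost every piecewise affine circle homeomorphism with two breaks is Morse--Smale.
\end{theorem*}

To our knowledge, the case of three or more breaks has remained open.

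\subsection{Statement of results}
We prove:

\begin{Theorem}\label{thm:main}
Let $(f_t)$ be a monotone family with a break. Then in any bounded interval, the set of $t$ with $\rho(t)\notin\Q$ has upper box dimension less than one. In particular it has Lebesgue measure zero.
\end{Theorem}

A bounded interval meets finitely many of the sets $\rho^{-1}([n,n+1])$. After subtracting an integer from $f_t$ and changing $t$ affinely, we may therefore assume that $\rho(0)=0$ and $\rho(1)=1$. We do so from now on, and put
$$\I=\{t\in(0,1):\rho(t)\notin\Q\},\qquad V=\nu(\T),\qquad \Lambda=Ke^{V}.$$

\subsubsection{Rates and hyperbolicity}
The dimension bound gives a rate of locking.

\begin{Cor}\label{cor:rate}
For a monotone family with a break there are $C,\epsilon>0$ such that, for all $Q\geq2$,
$$\Leb\{t\in[0,1]: f_t\text{ has no periodic orbit of period}\le Q\}\le CQ^{-\epsilon}.$$
\end{Cor}

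Call a piecewise affine circle homeomorphism \emph{Morse--Smale} if it has a finite, nonzero number of periodic orbits, none of which contains a break or has multiplier $1$.

\begin{Cor}\label{cor:MS}
Let $f$ be a piecewise affine circle homeomorphism other than a rotation. Then $f+t$ is Morse--Smale for all $t$ outside a set of Hausdorff dimension less than one. Hence, for every $b\ge2$, almost every piecewise affine homeomorphism with $b$ breaks is Morse--Smale.
\end{Cor}

\subsubsection{An $L^2$ bound}
For $t\in\I$ let $\mu_t$ be the invariant probability measure of $f_t$. One step of our proof needs no break, and yields the following.

\begin{Theorem}\label{thm:L2}
In any monotone family, $\mu_t$ has a density in $L^2(\T)$ for almost every $t\in\I$. Moreover the set of $t\in\I$ with $\|d\mu_t/dx\|_2^2>A$ has measure at most $8\Lambda/A$.
\end{Theorem}

\subsection{The method and its sources}
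Our argument resembles the proof by Athreya, Cheung and Masur~\cite{ACM} that Siegel--Veech transforms are square integrable. They compare each saddle connection with the edges of a canonical triangulation, so that connections can be counted by their homology classes. They then sort surfaces according to which connections are short, and bound the measure of each class in period coordinates. No theorem of~\cite{ACM} applies to our maps, which have no flat metric, but there are parallels. Closest returns correspond to the Delaunay edges. An orbit segment joining two points corresponds to a saddle connection, and is determined by its homology class. The parameter $t$ is the period coordinate.

The quantity that we follow is the $L^2$ norm of $d\mu_t/dx$ at a finite scale. Where it is large, $t$ is unusually close to a tongue. At a typical scale the break increases it by a definite factor, unless short connections cancel the break. Finally, few parameters have short connections at many scales.

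The link between this norm and the derivative of $\rho$ goes back to Brunovsk\'y~\cite{Brunovsky}; see also Matsumoto~\cite{Matsumoto}, and Tsujii~\cite{Tsujii} for a smooth counterpart of Theorem~\ref{thm:L2}. That an uncancelled break makes $\mu_t$ nonuniform is the idea behind the singularity theorems of Dzhalilov--Khanin~\cite{DK} and Liousse~\cite{Liousse05}. Our treatment of short connections is in the spirit of the nondivergence estimates of Minsky--Weiss~\cite{MW}.

\subsection{Organization of the paper}
Section~\ref{sec:closing} proves a closing lemma and relates the $L^2$ norm to the distance from a tongue. Section~\ref{sec:short} bounds the measure of parameters with short connections. In \S\ref{sec:decomp} we split $\I$ into three sets and prove Theorem~\ref{thm:main}. The other statements are proved in \S\ref{sec:apps}.

\section{Closest returns and a closing lemma}\label{sec:closing}
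In this section we fix $t\in\I$ and write $F=f_t$, $\alpha=\rho(t)$, $\mu=\mu_t$. The length of an interval $U$ is $|U|$, and we call $\mu(U)$ its \emph{mass}.

\subsection{Continued fractions}
Let $\alpha=[a_1,a_2,\dots]$ have convergents $p_n/q_n$, with $p_0/q_0=0/1$, and put $\theta_n=|q_n\alpha-p_n|$. Write $\|\cdot\|$ for the distance to $\Z$. We use the standard facts
\begin{gather*}
\frac1{2q_{n+1}}<\theta_n<\frac1{q_{n+1}},\qquad \theta_{n}\ge\theta_{n+1}+\theta_{n+2},\qquad q_{n+2}\ge2q_n,\\
a_1\cdots a_n\le q_n\le(a_n+1)q_{n-1},\qquad \|k\alpha\|\ge\theta_{n-1}\ \text{ for }0<|k|<q_n.
\end{gather*}
Any $q_n$ consecutive points of an orbit of the rotation by $\alpha$ leave only gaps shorter than $2/q_n$.

\subsection{Denjoy theory}
We need two classical facts on class $P$ maps with irrational rotation number~\cite[Chapter VI]{Herman79}. First, there is an increasing homeomorphism $h$ of $\R$ with
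$$h(0)=0,\qquad h(x+1)=h(x)+1,\qquad h\circ F=h+\alpha.$$
Thus $\mu(U)=|h(U)|$. Second, $|\log DF^{q_n}|\le V$ almost everywhere. Consequently,
\begin{equation}\label{eq:denjoy}
\text{if } h(U')=h(U)\pm\theta_n,\text{ then } e^{-V}\le|U'|/|U|\le e^V.
\end{equation}
Define $\gamma\in(0,1/2]$ by $2^{2\gamma}=1+e^{-V}$.

\begin{lemma}\label{lem:decay}
Let $U\subset\Delta$ be intervals with a common endpoint, with $\mu(\Delta)=\theta_n$ and $\mu(U)\le\theta_{n+d}$. Then $|U|\le2^{-\gamma(d-1)}|\Delta|$.
\end{lemma}

\begin{proof}
Suppose $d=2$. Move $h(U)$ away from the common endpoint by $\theta_{n+1}$. This gives an interval $U'$ disjoint from $U$, and $U'\subset\Delta$ because $\theta_{n+1}+\theta_{n+2}\le\theta_n$. By \eqref{eq:denjoy}, $(1+e^{-V})|U|\le|\Delta|$. In general, apply this $\lfloor d/2\rfloor$ times.
\end{proof}

\subsection{Closing an orbit}
For an interval $U$ and $k\ge1$, put
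$$H(U,k)=\Big(\sum_{i=0}^{k-1}\frac1{|F^{-i}U|}\Big)^{-1},$$
with $H=0$ if $U$ is a point. Given $x,y\in\R$, there is exactly one $s$ with $f_s^k(x)=y$, by \eqref{eq:family}.

\begin{lemma}\label{lem:closing}
Let $U$ be the interval between $F^k(x)$ and $y$. Suppose that $k\le q_n$ and $\mu(U)\le\theta_n$. If $f_s^k(x)=y$, then
$$\Lambda^{-1}H(U,k)\le|s-t|\le\Lambda H(U,k).$$
\end{lemma}

\begin{proof}
We may assume $s\ne t$. Put $x_i=f_s^i(x)$, and for $1\le i\le k$ let $G_i$ be the interval between $F(x_{i-1})$ and $x_i$. By \eqref{eq:family}, $|G_i|/|s-t|\in[K^{-1},K]$. The intervals $F^{k-i}G_i$ are consecutive and tile $U$. In particular $G_i\subset F^{i-k}U$.

The hypothesis makes the intervals $F^{-i}U$, $0\le i<k$, disjoint in $\T$. So $\log DF^{k-i}$ oscillates by at most $V$ on $F^{i-k}U$. Hence $|F^{k-i}G_i|/|U|$ is within a factor $\Lambda$ of $|s-t|/|F^{i-k}U|$. The former numbers sum to $1$, and the latter to $|s-t|/H(U,k)$.
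\end{proof}

\subsection{Energy}
Cut $[0,1)$ into $2^j$ intervals of mass $2^{-j}$, which we call the \emph{cells of generation $j$}. Define
$$E_j=E_j(t)=\sum_{U}\frac{\mu(U)^2}{|U|},$$
where $U$ runs over these cells. This is the squared $L^2$ norm of the step function equal to $\mu(U)/|U|$ on $U$. We have $E_0=1$. By the Cauchy--Schwarz inequality, $E_j$ is nondecreasing in $j$.

\begin{lemma}\label{lem:energy}
If $\theta_n\le2^{-j-1}$, then
$$\dist(t,T_{p_n/q_n})\le\frac{4\Lambda}{E_j}\,\Big|\alpha-\frac{p_n}{q_n}\Big|.$$
\end{lemma}

\begin{proof}
Write $p,q,\theta$ for $p_n,q_n,\theta_n$, and let $g=h^{-1}$. Let $U$ be a cell of generation $j$, with $h(U)=[a,b)$. Since $g$ is increasing,
$$\int_a^{b-\theta}\big(g(u+\theta)-g(u)\big)\,du=\int_{b-\theta}^bg-\int_a^{a+\theta}g\le\theta|U|.$$
The range of integration on the left has length at least $\mu(U)/2$. Applying Cauchy--Schwarz and summing over $U$, we get
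$$\int_0^1\frac{du}{g(u+\theta)-g(u)}\ge\frac{E_j}{4\theta}.$$
Let $U_x$ be the interval between $F^q(x)$ and $x+p$, which has mass $\theta$. Since $\mu$ is invariant, the $\mu$-average of $1/H(U_x,q)$ is $q$ times the last integral. So $H(U_x,q)\le4\theta/(qE_j)$ for some $x$. The parameter $s$ with $f_s^q(x)=x+p$ lies in $T_{p/q}$, and Lemma~\ref{lem:closing} finishes the proof.
\end{proof}

\section{Measure bounds for short connections}\label{sec:short}
Fix $x,y\in\R$. A \emph{connection} from $x$ to $y$ is an orbit segment with $f_s^k(x)=y+l$, where $k\ge1$ and $l\in\Z$. Each class $(k,l)$ is realized at exactly one parameter $s$. Let $S_k$ be the set of these parameters for a given $k$.

\subsection{Close approaches}
Let $i\ge0$ and $\ell\ge1$ be integers. We say that $t$ has an \emph{$(i,\ell)$-approach} if there are $k$ and $s\in S_k$ such that $|s-t|\le2^{-i-\ell}$ and $s$ is the only point of $S_1\cup\dots\cup S_k$ in $[t-2^{-i},t+2^{-i}]$. A \emph{chain} is a finite sequence $(i_1,\ell_1),\dots,(i_r,\ell_r)$ with $i_{b+1}\ge i_b+\ell_b$ for all $b<r$. A \emph{dyadic interval of order $i$} is an interval $[a2^{-i},(a+1)2^{-i})\subset[0,1)$ with $a\in\Z$.

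\begin{lemma}\label{lem:chain}
Fix a chain, and let $M\ge i_r+\ell_r$. The dyadic intervals of order $M$ that contain a parameter having all the approaches in the chain have total length at most $6^r2^{-(\ell_1+\dots+\ell_r)}$.
\end{lemma}

\begin{proof}
Let $t,t'$ lie in one dyadic interval of order $i+1$. Suppose that they have $(i,\ell)$-approaches, given by $s\in S_k$ and $s'\in S_{k'}$ with $k\le k'$. Then $|s-t'|\le2^{-i-\ell}+2^{-i-1}\le2^{-i}$, and so $s=s'$. All such parameters therefore lie within $2^{-i-\ell}$ of one point.

It follows that inside a dyadic interval of order $i$, the parameters with an $(i,\ell)$-approach meet at most six dyadic intervals of order $i+\ell$. These make up a fraction at most $6\cdot2^{-\ell}$ of its length. Apply this to the members of the chain in turn.
\end{proof}

\subsection{Short connections give close approaches}
Let $m\ge1$ be an integer so large that
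\begin{equation}\label{eq:m1}
\lceil\gamma d/2\rceil\le\gamma(d-1)-\log_2(2\Lambda^3)\qquad\text{for all }d\ge m.
\end{equation}

\begin{lemma}\label{lem:short}
Let $t\in\I$ and $k\geq1$, and let $n$ be the least index with $k<q_n$. Suppose that
$$\|h(y)-h(x)-k\alpha\|<\theta_{n+d}\qquad\text{for some }d\ge m.$$
Then $t$ has an $(i,\ell)$-approach, given by a point of $S_k$, with $\ell=\lceil\gamma d/2\rceil$. Every point of $S_1\cup\dots\cup S_{k-1}$ is at distance greater than $2^{-i}$ from $t$. Moreover $2^{-i}\ge H(\Delta,k)/(2\Lambda^2)$ for some interval $\Delta$ of mass $\theta_n$.
\end{lemma}

\begin{proof}
After adding an integer to $y$, the interval $U$ between $F^k(x)$ and $y$ has mass less than $\theta_{n+d}$. Let $\Delta\supset U$ be an interval of mass $\theta_n$ with endpoint $y$, and put $H=H(\Delta,k)<1$. Let $f_s^k(x)=y$. We apply Lemma~\ref{lem:decay} to each of the pairs $F^{-i}U\subset F^{-i}\Delta$, and then Lemma~\ref{lem:closing}. This gives
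\begin{equation}\label{eq:near}
|s-t|\le\Lambda\,2^{-\gamma(d-1)}H.
\end{equation}

Now let $(k',l)\ne(k,0)$ be another class with $1\le k'\le k$, realized at the parameter $s'$. The interval between $F^{k'}(x)$ and $y+l$ has mass at least
$$|(k-k')\alpha+l|-\theta_{n+d}\ge\theta_{n-1}-\theta_{n+1}\ge\theta_n.$$
So it contains $\Delta'+l$, where $\Delta'$ is one of the two intervals of mass $\theta_n$ with endpoint $y$. Let $x'$ be the point that $F^{k'}$ sends to the endpoint of $\Delta'+l$ other than $y+l$. By monotonicity, the parameter at which $x'$ reaches $y+l$ in $k'$ steps lies between $t$ and $s'$. Lemma~\ref{lem:closing} and \eqref{eq:denjoy} now give
\begin{equation}\label{eq:far}
|s'-t|\ge\Lambda^{-1}H(\Delta',k')\ge\Lambda^{-1}H(\Delta',k)\ge\Lambda^{-2}H.
\end{equation}
Let $i$ be the least integer with $2^{-i}<\Lambda^{-2}H$. Then $2^{-i}\ge H/(2\Lambda^2)$, and the lemma follows from \eqref{eq:m1}, \eqref{eq:near} and \eqref{eq:far}.
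\end{proof}

\subsection{Counting short levels}
For $t\in\I$ and $N\ge1$, let $b_{x,y}(t)$ be the number of \emph{levels} $n\in\{1,\dots,N\}$ such that
\begin{equation}\label{eq:witness}
\|h(y)-h(x)-k\alpha\|<\theta_{n+m}\qquad\text{for some }0<k<q_n.
\end{equation}
Call $t$ \emph{$N$-regular} if $q_N\le e^{8N}$ and every interval of mass $\theta_N$ has length at least $e^{-17N}$.

\begin{Prop}\label{prop:moment}
Let $N$ be large in terms of $m$ and $\Lambda$. Let $\mathcal A$ be a set of $N$-regular parameters, no two of which lie in the same dyadic interval of order $41N$. Then for all $x,y$,
$$2^{-41N}\sum_{t\in\mathcal A}2^{\gamma b_{x,y}(t)/4}\le\big(1+21\cdot2^{-\gamma m/4}\big)^{41N}.$$
\end{Prop}

\begin{proof}
Let $t\in\mathcal A$. Consider an integer $k$ that satisfies \eqref{eq:witness} at some level at most $N$. The levels at most $N$ at which it does so form an interval $[n,n']$, where $n$ is the least index with $k<q_n$. Apply Lemma~\ref{lem:short} with $d=n'-n+m$. We obtain an $(i,\ell)$-approach with
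$$\ell\ge\gamma m/2,\qquad \ell\ge\gamma(n'-n+1)/2,\qquad \ell\le N.$$
Regularity gives $H(\Delta,k)\ge e^{-17N}/q_N\ge e^{-25N}$, so $i\le40N$.

Let $k<\tilde k$ be two such integers, with approaches $(i,\ell)$ and $(\tilde\imath,\tilde\ell)$. If $s\in S_k$ gives the first approach, then $2^{-\tilde\imath}<|s-t|\le2^{-i-\ell}$ by Lemma~\ref{lem:short}. So the approaches, ordered by $k$, form a chain, possibly empty, with $\sum\ell_b\ge\gamma b_{x,y}(t)/2$.

By Lemma~\ref{lem:chain}, the left side of the inequality to be proved is at most the sum of $6^r2^{-\sum\ell_b/2}$ over all chains with $i_b\le40N$ and $\ell_b\ge\gamma m/2$. Such a chain assigns at most one value $\ell$ to each $i\in\{0,\dots,40N\}$. The sum is therefore at most
$$\Big(1+6\sum_{\ell\ge\gamma m/2}2^{-\ell/2}\Big)^{40N+1}\le\big(1+21\cdot2^{-\gamma m/4}\big)^{41N}.\qedhere$$
\end{proof}

\section{Decomposing the irrational set}\label{sec:decomp}
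In this section the family has a break at $c$, of size at least $\sigma$. Choose $\epsilon_0>0$ with
\begin{equation}\label{eq:eps0}
\nu\{y\in\T:0<\|y-c\|<\epsilon_0\}\le\sigma/4.
\end{equation}
Put $\beta=\gamma\sigma/(256V)$. Fix $m$ satisfying \eqref{eq:m1} and
\begin{equation}\label{eq:m2}
2^{-\gamma(m-1)}<\epsilon_0,\qquad \big(1+21\cdot2^{-\gamma m/4}\big)^{41}\le2^{\beta}.
\end{equation}
Put $A=e^{32(m+1)}$ and $\eta=1/(32(A+1)^{m+1})$. Finally, fix an integer $r\geq1$ with
\begin{equation}\label{eq:r}
3\cdot2^{-r}<\eta,\qquad\frac{\eta+3\cdot2^{-r}}{\eta-3\cdot2^{-r}}<e^{\sigma/4},
\end{equation}
and set $\kappa=\log(1+4^{-r})/(6r)\in(0,1)$. None of these constants depends on $t$ or $N$.

\subsection{An uncancelled break raises the energy}
For $t\in\I$ and $n\ge1$ let
$$Z_n=\{y\in\T\setminus\{c\}:\|h(y)-h(c)-k\alpha\|<\theta_{n+m}\text{ for some }|k|<q_n\}.$$
The level $n$ is \emph{clean} if $\nu(Z_n)\le\sigma/2$. It is \emph{thick} if $a_{n+1},\dots,a_{n+m+1}$ are all at most $A$.

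For $n\ge8$ we have $q_n\ge16$, and we define $j_n\geq 1$ by $8/q_n\le2^{-j_n}<16/q_n$. This sequence is nondecreasing, and $j_{n+2}\ge j_n+1$.

\begin{lemma}\label{lem:gain}
If $n\ge8$ is clean and thick, then $E_{j_n+r}\ge(1+4^{-r})E_{j_n}$.
\end{lemma}

\begin{proof}
Write $p,q$ for $p_n,q_n$, and let $U$ be a cell of generation $j_n$. We first find two subintervals of $U$ with equal masses and different lengths.

Some point $c'\equiv F^{-l}(c) \pmod 1$, with $0\le l<q$, has $h(c')$ within $1/q$ of the midpoint of $h(U)$. Let $W$ be the open interval around $c'$ with mass $\theta_{n+m}$ on each side. Since $2\theta_{n+m}\le\theta_{n-1}$, the intervals $F^iW$, $0\le i<q$, are disjoint in $\T$. They lie in $Z_n\cup\{c\}$, and $F^l(c')\equiv c$.

Put $\Psi=\sum_{i<q}\psi_t\circ F^i$, so that $DF^q=e^{\Psi}$ almost everywhere. For $z<c'<z'$ in $W$, the difference $\Psi(z')-\Psi(z)$ is within $\nu(Z_n)\le\sigma/2$ of $d\psi_t(\{c\})$. Hence on one of the two halves $W'$ of $W$, either $\Psi\ge\sigma/4$ throughout or $\Psi\le-\sigma/4$ throughout. Thus $W'$ and $W''=F^q(W')-p$ both have mass $\theta_{n+m}$, and
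\begin{equation}\label{eq:ratio}
\big|\log(|W''|/|W'|)\big|\ge\sigma/4.
\end{equation}
Their images under $h$ lie within $\theta_{n+m}+\theta_n<2/q$ of $h(c')$. As $\mu(U)\ge8/q$, both are contained in $U$. Thickness gives
$$\frac{\theta_{n+m}}{\mu(U)}>\frac{q}{32\,q_{n+m+1}}\ge\eta.$$

Now let $U_1,\dots,U_{2^r}$ be the cells of generation $j_n+r$ in $U$. Put $w_i=|U_i|/|U|$ and $\xi=\sum_i|w_i-2^{-r}|$. Approximating from inside and outside by unions of the $U_i$, we see that every interval $X\subset U$ satisfies
$$\left|\frac{|X|}{|U|}-\frac{\mu(X)}{\mu(U)}\right|\le\xi+2\cdot2^{-r}.$$
If $\xi\le2^{-r}$, this bound for $W'$ and $W''$, together with \eqref{eq:r}, contradicts \eqref{eq:ratio}. So $\xi>2^{-r}$. By Cauchy--Schwarz,
$$\frac{|U|}{\mu(U)^2}\sum_i\frac{\mu(U_i)^2}{|U_i|}=\sum_i\frac{4^{-r}}{w_i}=1+\sum_i\frac{(w_i-2^{-r})^2}{w_i}\ge1+\xi^2>1+4^{-r}.$$
Summing over $U$ proves the lemma.
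\end{proof}

\subsection{Three classes of parameters}
Let $N$ be large and put $Q=e^{8N}$. For $t\in\I$ define $J=J(t)$ by $2^{-J-2}<\theta_{2N-1}\le2^{-J-1}$. We split $\I$ into
\begin{align*}
\I_0&=\{t:q_{2N}>Q\},\\
\I_1&=\{t:q_{2N}\le Q,\ E_J\ge e^{\kappa N}\},\\
\I_2&=\{t:q_{2N}\le Q,\ E_J<e^{\kappa N}\}.
\end{align*}
We cover each of them by intervals whose total length is exponentially small in $N$.

\subsubsection{Large denominators}\label{sec:I0}
If $t\in\I_0$, then $q_n\le Q<q_{n+1}$ for some $0\le n<2N$. Lemma~\ref{lem:energy} with $j=0$ gives
$$\dist(t,T_{p_n/q_n})\le\frac{4\Lambda}{q_nQ}\le4\Lambda\,Q^{-1/2}(a_1\cdots a_n)^{-3/2}.$$
The sum of $(a_1\cdots a_n)^{-3/2}$ over all sequences of length $n$ is $\zeta(3/2)^n\le e^n$. So $\I_0$ is covered by intervals of total length at most $8\Lambda e^{-2N}$, each attached to an end of a tongue with denominator at most $Q$. Keeping only the longest interval at each end leaves at most $2(Q+1)^2$ of them.

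\subsubsection{Large energy}\label{sec:I1}
If $t\in\I_1$, then Lemma~\ref{lem:energy} puts $t$ within $4\Lambda e^{-\kappa N}q^{-2}$ of $T_{p/q}$, where $p/q=p_{2N-1}/q_{2N-1}$ and $q\le Q$. There are at most $q+1$ tongues with denominator $q$ to consider. So $\I_1$ is covered by at most $2(Q+1)^2$ intervals, of total length at most
$$8\Lambda e^{-\kappa N}\sum_{q\le Q}\frac{q+1}{q^2}=O(Ne^{-\kappa N}).$$

\subsubsection{Small energy}\label{sec:I2}
Let $t\in\I_2$. We show that $t$ is regular and has many short connections.

First, $2^{-J}\ge2\theta_{2N-1}>1/Q$. Since $E_J<e^N$, each cell of generation $J$ has length at least $4^{-J}e^{-N}\ge e^{-17N}$. For large $N$ we have $\theta_N\ge8\theta_{2N-1}>2^{1-J}$, so every interval of mass $\theta_N$ contains such a cell, modulo $1$. Hence $t$ is $N$-regular.

Next, more than $N/4$ of the levels $n\le N$ are not clean. Suppose otherwise. Because $a_1\cdots a_{2N}\le Q$, at most $8N/\log A$ of these partial quotients exceed $A$. So at most $N/4$ of the levels $n\le N$ are not thick, and at least $N/3$ levels in $[8,N]$ are clean and thick. Choose at least $N/(6r)$ of them, at mutual distances at least $2r$. The corresponding $j_n$ differ by at least $r$. For large $N$ they satisfy $j_n+r\le J$, because $2^{-j_n}>8\theta_N$ and $2^{-J}<4\theta_{2N-1}$. Lemma~\ref{lem:gain} then gives $E_J\ge(1+4^{-r})^{N/(6r)}=e^{\kappa N}$, a contradiction.

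Consider a level $n\le N$ that is not clean. By \eqref{eq:eps0}, the points $y\in Z_n$ with $\|y-c\|\ge\epsilon_0$ have $\nu$-measure greater than $\sigma/4$. An interval of mass less than $\theta_{n+m}\le\theta_{1+m}$ has length less than $\epsilon_0$, by Lemma~\ref{lem:decay} and \eqref{eq:m2}. So for these $y$ the integer $k$ in the definition of $Z_n$ is not zero. According to the sign of $k$, the level $n$ is counted in $b_{c,y}(t)$ or in $b_{y,c}(t)$. Summing over the levels that are not clean, we obtain
\begin{equation}\label{eq:many}
\int_\T\frac{b_{c,y}(t)+b_{y,c}(t)}2\,\frac{d\nu(y)}V\ge\frac{\sigma N}{32V}.
\end{equation}

Now form $\mathcal A$ by choosing one point of $\I_2$ from each dyadic interval of order $41N$ that meets $\I_2$. By \eqref{eq:many} and Jensen's inequality, each $t\in\mathcal A$ satisfies
$$2^{2\beta N}\le\int_\T\frac{2^{\gamma b_{c,y}(t)/4}+2^{\gamma b_{y,c}(t)/4}}2\,\frac{d\nu(y)}V.$$
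We sum over $\mathcal A$, and use Proposition~\ref{prop:moment} and \eqref{eq:m2} under the integral. The result is
$$2^{-41N}\,\#\mathcal A\cdot 2^{2\beta N}\le2^{\beta N}.$$
So $\I_2$ is covered by at most $2^{41N}$ intervals, of total length at most $2^{-\beta N}$.

\subsection{Proof of Theorem~\ref{thm:main}}
By \S\S\ref{sec:I0}--\ref{sec:I2} there is $\tau\in(0,1)$ such that, for every large $N$, the set $\I$ is covered by at most $e^{30N}$ intervals of total length at most $e^{-\tau N}$. Given a small $\delta>0$, choose $N$ with $e^{-31(N+1)}<\delta\le e^{-31N}$. The number of intervals of length $\delta$ needed to cover $\I$ is at most
$$\delta^{-1}e^{-\tau N}+e^{30N}\le2\delta^{-1}e^{-\tau N}=O(\delta^{-1+\tau/31}).$$
Thus the upper box dimension of $\I$ is at most $1-\tau/31$.\qed

\section{Applications}\label{sec:apps}

\subsection{Proof of Corollary~\ref{cor:rate}}
Let $p/q=[a_1,\dots,a_n]\in(0,1)$ be reduced, with $a_n\ge2$ and $q\ge3$. Let $p'/q'$ be its preceding convergent, so that $q\ge2q'$. The number
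$$\alpha=[a_1,\dots,a_{n-1},a_n-1,1,1,\dots]$$
has the consecutive convergents $p'/q'$, $(p-p')/(q-q')$ and $p/q$. Hence $p/q$ lies between $\alpha$ and $p'/q'$, and $|q'\alpha-p'|<1/(q-q')\le\min(1/2,2/q)$.

Take $t\in\I$ with $\rho(t)=\alpha$. The tongue $T_{p/q}$ lies between $t$ and $T_{p'/q'}$. By Lemma~\ref{lem:energy} with $j=0$, it is contained in the $8\Lambda/q$-neighborhood of $t$. The set in the corollary therefore lies in the $8\Lambda/Q$-neighborhood of $\I$, whose measure is $O(Q^{-\epsilon})$ by Theorem~\ref{thm:main}.\qed

\subsection{Proof of Corollary~\ref{cor:MS}}
Discard the parameters with irrational rotation number. Discard also those at which some break is periodic; there are countably many, one for each break and each class $(k,l)$. By Theorem~\ref{thm:main} and periodicity in $t$, the discarded set has Hausdorff dimension less than one.

Let $t$ be a remaining parameter, with $\rho(t)=p/q$, and put $G=f_t^q-p$. Then $G$ is affine near each of its fixed points. The set of fixed points with slope $1$ is therefore both open and closed. It is not all of $\R$, since no break is periodic, so it is empty. Thus all fixed points of $G$ are hyperbolic, and they are finite in number modulo $1$.

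For the last assertion, take as coordinates the positions of the breaks, the lengths of the images of the intervals between them, and the image of the first break. The families $f+t$ are the lines in the last coordinate direction, and Fubini's theorem applies.\qed

\subsection{Proof of Theorem~\ref{thm:L2}}
Fix $j$, and choose $n$ so large that $\theta_n\le2^{-j-1}$ for every irrational $\alpha$. If $E_j(t)>A$, then by Lemma~\ref{lem:energy} $t$ lies within $4\Lambda/(Aq_n^2)$ of $T_{p_n/q_n}$, on the side determined by the parity of $n$. The numbers with given $a_1,\dots,a_n$ fill an interval of length at least $1/(2q_n^2)$. So the sum of $q_n^{-2}$ over all such sequences is at most $2$, and
$$\Leb\{t\in\I:E_j(t)>A\}\le8\Lambda/A.$$
These sets increase with $j$, so the same bound holds for $\sup_jE_j$.

The step functions defining $E_j$ form a martingale with respect to Lebesgue measure, and the mesh of the cells tends to zero. When $\sup_jE_j$ is finite, they converge in $L^2$ to a density of $\mu_t$, whose squared norm is $\sup_jE_j$.\qed

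\subsection{Higher genus}
Our results concern circle homeomorphisms only, and the conjecture for general affine interval exchanges is not proved here. Lemma~\ref{lem:chain} uses nothing about the circle. However, \S\ref{sec:closing} relies on Denjoy's inequality, and \S\ref{sec:I1} on there being only $O(q)$ tongues of period $q$. The second point leads us to ask:

\begin{question*}
In a monotone family of affine interval exchanges, is the number of connections of combinatorial length at most $Q$ between discontinuities $O(Q^2)$?
\end{question*}

\begin{thebibliography}{99}
\bibitem{Arnold} V.~I. Arnold, \emph{Small denominators I. Mappings of the circle onto itself}, Izv. Akad. Nauk SSSR Ser. Mat. 25 (1961).
\bibitem{ACM} J.~S. Athreya, Y. Cheung and H. Masur, \emph{Siegel--Veech transforms are in $L^2$}, with an appendix by J.~S. Athreya and R. R\"uhr, J. Mod. Dyn. 14 (2019).
\bibitem{Boyd} C. Boyd, \emph{On the structure of the family of Cherry fields on the torus}, Ergodic Theory Dynam. Systems 5 (1985).
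\bibitem{Brunovsky} P. Brunovsk\'y, \emph{Generic properties of the rotation number of one-parameter diffeomorphisms of the circle}, Czechoslovak Math. J. 24 (1974).
\bibitem{DK} A.~A. Dzhalilov and K.~M. Khanin, \emph{On an invariant measure for homeomorphisms of a circle with a point of break}, Funct. Anal. Appl. 32 (1998).
\bibitem{Gh} S. Ghazouani, \emph{Teichm\"uller dynamics, dilation tori and piecewise affine circle homeomorphisms}, Comm. Math. Phys. 383 (2021).
\bibitem{GhInv} S. Ghazouani, \emph{Une invitation aux surfaces de dilatation}, preprint, 2019.
\bibitem{GS} J. Graczyk and G. \'Swi\c{a}tek, \emph{Critical circle maps near bifurcation}, Comm. Math. Phys. 176 (1996).
\bibitem{Herman77} M.~R. Herman, \emph{Mesure de Lebesgue et nombre de rotation}, Lecture Notes in Math. 597, Springer, 1977.
\bibitem{Herman79} M.~R. Herman, \emph{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES 49 (1979).
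\bibitem{KV} K.~M. Khanin and E.~B. Vul, \emph{Circle homeomorphisms with weak discontinuities}, Adv. Soviet Math. 3, Amer. Math. Soc., 1991.
\bibitem{Khmelev} D.~V. Khmelev, \emph{Rational rotation numbers for homeomorphisms with several break-type singularities}, Ergodic Theory Dynam. Systems 25 (2005).
\bibitem{Liousse95} I. Liousse, \emph{Dynamique g\'en\'erique des feuilletages transversalement affines des surfaces}, Bull. Soc. Math. France 123 (1995).
\bibitem{Liousse05} I. Liousse, \emph{Nombre de rotation, mesures invariantes et ratio set des hom\'eomorphismes affines par morceaux du cercle}, Ann. Inst. Fourier 55 (2005).
\bibitem{Matsumoto} S. Matsumoto, \emph{Derivatives of the rotation number of one parameter families of circle diffeomorphisms}, Kodai Math. J. 35 (2012).
\bibitem{MW} Y. Minsky and B. Weiss, \emph{Nondivergence of horocyclic flows on moduli space}, J. Reine Angew. Math. 552 (2002).
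\bibitem{Swiatek} G. \'Swi\c{a}tek, \emph{Rational rotation numbers for maps of the circle}, Comm. Math. Phys. 119 (1988).
\bibitem{Tsujii} M. Tsujii, \emph{Rotation number and one-parameter families of circle diffeomorphisms}, Ergodic Theory Dynam. Systems 12 (1992).
\end{thebibliography}

\end{document}
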